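\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathfrak M}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pom}{\partial\Omega}
\newcommand{\bad}{\mathsf{Bad}}
\newcommand{\tree}{\mathsf{Tree}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
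\def\avint{\Xint-}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability of $p$-harmonic and elliptic measures]{Rectifiability of $p$-harmonic and elliptic measures in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^{n+1}$ be any open set and let $E\subset\pom$ satisfy $\HH^n(E)<\infty$. We show that, for every $1<p<\infty$, if $p$-harmonic measure is absolutely continuous with respect to $\HH^n$ on $E$, then it is rectifiable there. The same holds for linear and quasilinear operators whose coefficients have square summable oscillation near the points of $E$. This includes the Dahlberg--Kenig--Pipher operators on domains with Ahlfors regular boundary, and the square summability is optimal. The proof does not use singular integrals.
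\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our main theorem concerns the operators
\[
\LL u=\dv a(A(y),\nabla u),\qquad a(A,\xi)=(A\xi\cdot\xi)^{\frac{p-2}2}A\xi,\qquad 1<p<\infty,
\]
in $\R^N$, $N=n+1\ge2$. Here $A(\cdot)$ is a real, measurable, bounded and uniformly elliptic matrix, which is symmetric if $p\ne2$. Let $\Omega,O\subset\R^N$ be open sets, and suppose that
\begin{equation}\label{setting}
0\le u\in W^{1,p}_{\loc}(O),\qquad \LL u=0\ \text{ in }O\cap\Omega,\qquad u=0\ \text{ quasi-everywhere in }O\setminus\Omega.
\end{equation}
Then $\mu=\LL u$ is a nonnegative Radon measure on $O\cap\pom$. For $A=I$ it is the $p$-harmonic measure associated with $u$. If $p=2$ and $u$ is a Green function, it is an elliptic measure, and harmonic measure when $A=I$.

The coefficients will only be tested on balls that essentially lie in $\Omega$. Fix $\ve_0>0$, as small as one wishes. Call a ball $B$ \emph{free} if $\operatorname{cap}_p(\overline{2B}\setminus\Omega,4B)\le\ve_0\,r(B)^{N-p}$. With $A_B=\avint_BA$ and $\osc_BA=(\avint_B|A-A_B|^2)^{1/2}$, put
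\[
\alpha_K(x,r)=\sup\bigl\{\osc_BA:\ B\text{ free},\ \overline B\subset B(x,r),\ r(B)>r/K\bigr\}.
\]
Our hypothesis at a boundary point $x$ is
\begin{equation}\label{SD}
\int_0^1\alpha_K(x,r)^2\,\frac{dr}r<\infty\qquad\text{for every }K>1.
\end{equation}

\begin{theorem}\label{main}
Let $n\ge1$ and $1<p<\infty$. Let $\Omega\subset\R^{n+1}$ be any open set, let $u$ satisfy \eqref{setting}, and let $\mu=\LL u$. Let $E\subset O\cap\pom$ be a Borel set with $\HH^n(E)<\infty$, such that \eqref{SD} holds at $\HH^n$-almost every $x\in E$.
\begin{itemize}
\item[(a)] If $\mu\ll\HH^n$ on $E$, then countably many rotated Lipschitz graphs cover $\mu$-almost all of $E$.
\item[(b)] If $\HH^n\ll\mu$ on $E$, then countably many rotated Lipschitz graphs cover $\HH^n$-almost all of $E$.
\end{itemize}
\end{theorem}

Condition \eqref{SD} is trivial for the $p$-Laplacian. It follows from a square Dini bound on the mean oscillation of $A$, and also from the Dahlberg--Kenig--Pipher (DKP) condition when $\pom$ is Ahlfors regular; see Section \ref{seccor}. It does not force $A$ to have a limit at $x$. Capacity appears in it because, if only balls contained in $\Omega$ were tested, one could make the condition empty by deleting a discrete set from $\Omega$.

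Two further results complete the picture. The first treats the dimensions above $n$, and the second shows that \eqref{SD} is the exact threshold.

\begin{theorem}\label{above}
Let $u$ satisfy \eqref{setting}, let $s>n$, and let $E\subset O\cap\pom$ be a Borel set with $\HH^s(E)<\infty$. Suppose that $\lim_{r\to0}\alpha_K(x,r)=0$ for all $K$ and $\HH^s$-almost every $x\in E$. Then $\mu|_E$ and $\HH^s|_E$ are mutually singular.
\end{theorem}

\begin{theorem}\label{sharp}
Let $p=2$ and $n\ge1$. Let $\varpi:(0,\infty)\to(0,1]$ be nondecreasing, with $\int_0^1\varpi(r)^2\,dr/r=\infty$. There are a domain $\Omega$ and a symmetric uniformly elliptic matrix with $|A(y)-I|\le\varpi(\dist(y,\pom))$ for which both \textup{(a)} and \textup{(b)} fail, for suitable $u$ and $E$.
\end{theorem}

For $p=2$ and $A=I$, Theorem \ref{main} is the theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM}, which answered a question of Bishop \cite{Bi}. Their proof bounds the Riesz transform of harmonic measure and then appeals to the work of Nazarov, Tolsa and Volberg on the David--Semmes problem; see the survey \cite{To2}. With layer potentials in place of the Riesz transform, it was extended to H\"older coefficients by Prat, Puliatti and Tolsa \cite{PPT}. The best result of this type that we know comes from the work of Molero, Mourgoglou, Puliatti and Tolsa \cite{MMPT} and of Merlo, Mourgoglou and Puliatti \cite{MMP}. It concerns linear operators in bounded Wiener regular domains, with $n\ge2$, and requires the mean oscillation $w$ of $A$ to satisfy $\int_0^1w(r)\log(1/r)\,dr/r<\infty$.

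Beyond that class, the results we know assume some regularity of the domain. For $p$-harmonic measure, Lewis and Vogel \cite{LV} and Hofmann, Le, Martell and Nystr\"om \cite{HLMN} deduce uniform rectifiability from scale invariant hypotheses on Ahlfors regular boundaries. For DKP operators, Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ} do so in uniform domains with Ahlfors regular boundary. Without connectivity, an $L^1$ Carleson condition is used in \cite{AGMT}. Qualitative results in uniform domains appear in \cite{AM,TZ}. David and Mayboroda \cite{DM} showed that some condition on $A$ is needed, and the square Dini condition goes back to Fabes, Jerison and Kenig \cite{FJK}. For harmonic measure, Theorem \ref{above} was proved by Tolsa \cite{To1} under a local capacity density condition. Its analogue for small $s$ is false \cite{DJJ,CJT}.

Singular integrals are not available in our setting, and we argue directly with the equation. Several ingredients are borrowed. The idea of working where the gradient is almost maximal comes from Alt and Caffarelli \cite{AC} and from \cite{LV,HLMN}. Lemma \ref{touch} is a form of Caffarelli's lemma on linear behavior at regular points \cite{CS}. The linearization in Lemma \ref{linear} is modeled on De Silva's \cite{DS}. The final integrations by parts are in the spirit of Kenig and Pipher \cite{KP}. Blow-ups of Green functions in arbitrary domains are used, for a different purpose, by Badger and Jain \cite{BJ}. Our conclusions are qualitative: we do not prove uniform rectifiability under a weak-$A_\infty$ hypothesis.

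Section 2 fixes the notation. Section 3 develops the blow-ups and proves Theorem \ref{above}. Theorem \ref{main} is proved in Section 4 and Theorem \ref{sharp} in Section 5. Section 6 gives two corollaries.

\section{Some notation}

We write $y=(y',y_N)$ and $\Hh=\{y_N>0\}$. The symbols $\lesssim$ and $\sim$ denote inequalities up to constants. The upper density of $\mu$ is $\Theta^{s,*}(x,\mu)=\limsup_{r\to0}\mu(B(x,r))/(2r)^s$.

The matrix $A(y)$ takes values in the compact convex set $\MM$ of matrices with $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$, symmetric if $p\neq2$. The matrix $D_\xi a(A,\xi)$ is elliptic with constants $\sim|\xi|^{p-2}$. The \emph{flux} of the linear function with gradient $\xi\ne0$ is
\[
\Pi(A,\xi)=a(A,\xi)\cdot\xi/|\xi|.
\]
It is homogeneous of degree $p-1$ in $\xi$. We define $\lambda(A)\sim1$ by $\Pi(A,\lambda(A)e_N)=1$.

We freely use the Caccioppoli and Harnack inequalities, the H\"older continuity of solutions and the comparison principle \cite{HKM}. An equation with constant $A$ is called \emph{frozen}. Its solutions have interior $C^{1,\alpha}$ bounds and satisfy $|\nabla U(y)|\lesssim r^{-1}\sup_{B(y,r)}|U|$ \cite{Tk}. They are real analytic where $\nabla U\ne0$. For $\Lambda'$ large, the Hopf barrier
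\[
\vphi_0(y)=\exp(-\Lambda'|y|^2)-\exp(-\Lambda')
\]
is a subsolution of every frozen equation in $1/2\le|y|\le1$. So is $l+c\vphi_0$, if $l$ is affine and $c>0$ is small compared with $|\nabla l|$.

A function $u$ as in \eqref{setting} is a subsolution in $O$, and we use its upper semicontinuous representative. Since $\mu$ does not charge sets of zero capacity, $u=0$ $\mu$-almost everywhere. Moreover,
\begin{equation}\label{basic}
\mu(B)\lesssim r(B)^{N-p}\bigl(\sup_{2B}u\bigr)^{p-1},\qquad \sup_Bu\lesssim\avint_{2B}u.
\end{equation}
For $p=2$ and bounded $\Omega$, the elliptic measure of $\LL$ is the measure $\mu$ attached to the Green function of the adjoint operator. No Wiener regularity is needed for this, since Perron and variational solutions with smooth data agree \cite[Chapter 9]{HKM}. Unbounded domains reduce to bounded ones as in \cite[Lemma 4.1]{AHM}.

\section{Preliminaries for the measure $\mu$}

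\subsection{Reduction to densities}\label{secred}
By \cite[Theorem 6.9]{Ma}, $\mu(E)\lesssim t\,\HH^s(E)$ if $\Theta^{s,*}\le t$ on $E$, and $\mu(E)\gtrsim t\,\HH^s(E)$ if $\Theta^{s,*}\ge t$ on $E$. So the set where $\Theta^{s,*}=\infty$ is $\HH^s$-null. If $\HH^s(E)<\infty$, the part of $E$ where $\Theta^{s,*}=0$ is $\mu$-null. On the set where $0<\Theta^{s,*}<\infty$, the two measures have the same null sets. By exhaustion, both parts of Theorem \ref{main} therefore follow from the next statement.

\begin{proposition}\label{prop}
Let $E$ be a Borel set with $\mu(E)>0$. Suppose that \eqref{SD} holds and $0<\Theta^{n,*}(x,\mu)<\infty$ at each $x\in E$. Then $E$ meets a rotated Lipschitz graph in a set of positive $\HH^n$ measure.
\end{proposition}

\subsection{The growth of $u$}

\begin{lemma}\label{replace}
Let $B$ be a ball of radius $1$ and suppose that $u\le M$ in $2B$. Let $h$ solve $\LL h=0$ in $B$, with $h-u\in W^{1,p}_0(B)$. Then $h\ge u$ and $\|h-u\|_{W^{1,p}(B)}\le C(M)\,\mu(B)^c$, where $c=c(p)>0$. Consequently, for all balls $B',B''\subset\frac12B$,
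\begin{equation}\label{harn}
\avint_{B'}u\le C\avint_{B''}u+C(M)\,|B''|^{-1}\mu(B)^c.
\end{equation}
\end{lemma}

\begin{proof}
By comparison, $u\le h\le M$. Testing with $h-u$ gives
\[
\int_B\bigl(a(A,\nabla h)-a(A,\nabla u)\bigr)\cdot\nabla(h-u)=\int_B(h-u)\,d\mu\le M\mu(B).
\]
Both energies are bounded by Caccioppoli's inequality, so the first estimate follows from the monotonicity of $a$. Harnack's inequality for $h$ then gives \eqref{harn}.
\end{proof}

In the rest of this section $s\ge n$ and $\tau=(s-N+p)/(p-1)$. Thus $\tau=1$ if $s=n$, and $\tau>1$ if $s>n$.

\begin{lemma}\label{growth}
If $u(x)=0$ and $\Theta^{s,*}(x,\mu)<\infty$, then $M(r):=\sup_{B(x,r)}u=O(r^\tau)$ as $r\to0$.
\end{lemma}

\begin{proof}
Otherwise there are $r_k\to0$ with $M(r_k)/r_k^\tau\to\infty$ and $M(8r_k)\lesssim M(r_k)$. Put $u_k=u(x+r_k\,\cdot)/M(r_k)$ and $M_k(t)=\sup_{B(0,t)}u_k$. The associated measures satisfy $\mu_k(B(0,t))\le\ve_kt^s$ for $t\le8$, with $\ve_k\to0$. We claim that
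\begin{equation}\label{smallM}
\lim_{t\to0}\limsup_{k\to\infty}M_k(t)=0.
\end{equation}
For $p>N$ this follows from the inequalities of Caccioppoli and Morrey. For $p\le N$ we use the estimate of Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM}: if $w\ge0$ is $\LL$-superharmonic in $B(0,3t)$ and $\nu=-\LL w$, then
\[
w(0)\le C\inf_{B(0,t)}w+C\int_0^{2t}\bigl(r^{p-N}\nu(B(0,r))\bigr)^{\frac1{p-1}}\,\frac{dr}r.
\]
With $w=M_k(3t)-u_k$ it gives $M_k(t)\le(1-C^{-1})M_k(3t)+C\ve_k^{1/(p-1)}t^\tau$, and \eqref{smallM} follows by iteration.

Now apply \eqref{harn} in $B(0,4)$, with $B'=B(0,2)$ and $B''=B(0,t)$. We get $\avint_{B(0,2)}u_k\to0$. By \eqref{basic}, this contradicts $M_k(1)=1$.
\end{proof}

\subsection{Blow-ups}\label{secblow}
Let $E$ be a Borel set with $\mu(E)>0$, on which $0<\Theta^{s,*}<\infty$ and $\alpha_K(x,r)\to0$ for all $K$. The last condition follows from \eqref{SD}, because $\alpha_K(x,r)\le\alpha_{2K}(x,r')$ for $r\le r'\le2r$. By Lemma \ref{growth} there are a compact set $F_0\subset E$ of positive measure and constants $L_0,r_0$ with
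\begin{equation}\label{F0}
u(y)\le L_0|y-x|^\tau\qquad\text{for }x\in F_0,\ |y-x|<r_0.
\end{equation}
By the differentiation theorem and Egorov's theorem, there is a compact set $F_1\subset F_0$ of positive measure such that, uniformly for $x\in F_1$ and for each $K$,
\begin{equation}\label{F1}
r^{-s}\mu(B(x,r)\setminus F_0)\to0\quad\text{and}\quad\alpha_K(x,r)\to0\qquad\text{as }r\to0.
\end{equation}
When \eqref{SD} holds, we also arrange that the integrals in \eqref{SD} converge uniformly on $F_1$.

\begin{lemma}\label{blow}
Let $x_k\in F_1$ and $r_k\to0$. Put $u_k=r_k^{-\tau}u(x_k+r_k\,\cdot)$, and let $A_k,\mu_k,\Omega_k$ be the corresponding rescaled objects. Along a subsequence, $u_k$ converges locally boundedly and in $L^p_{\loc}(\R^N)$ to a continuous function $U\ge0$ with $U(0)=0$. Each component $V$ of $\{U>0\}$ has the following properties.
\begin{itemize}
\item[(i)] $U(y)\le L_0|y-z|^\tau$ for all $y\in\R^N$ and $z\in\partial V$.
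\item[(ii)] If $V'\subset V$ is compact, then $V'$ misses $(F_0-x_k)/r_k$ for large $k$. Also $\mu_k(V')\to0$, and the $p$-capacity of $V'\setminus\Omega_k$ tends to $0$.
\item[(iii)] There is $A_V\in\MM$ such that $A_k\to A_V$ in $L^2_{\loc}(V)$. Moreover, $u_k\to U$ in $W^{1,p}_{\loc}(V)$, and $U$ solves the frozen equation with matrix $A_V$ in $V$.
\end{itemize}
If $s=n$, then $U$ is $L$-Lipschitz, with $L=C(n,p,\Lambda)L_0$.
\end{lemma}

\begin{proof}
We may assume that the sets $(F_0-x_k)/r_k$ converge locally to a closed set $F_\infty\ni0$. By \eqref{F0}, $\limsup u_k\le L_0\dist(\cdot,F_\infty)^\tau$ locally uniformly. By \eqref{F1}, $\mu_k\to0$ on compact subsets of $F_\infty^c$. So in each ball compactly contained in $F_\infty^c$, the solutions $h_k$ of Lemma \ref{replace} satisfy $h_k-u_k\to0$ in $W^{1,p}$, and a subsequence of $h_k$ converges locally uniformly. This defines $U$ off $F_\infty$, and we set $U=0$ on $F_\infty$. By Harnack's inequality, $U$ is either positive or identically zero on each component of $F_\infty^c$. Hence $V$ is such a component, and (i) follows.

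Locally in $V$ we have $h_k\ge c>0$, while $u_k=0$ quasi-everywhere off $\Omega_k$. Testing the capacity with a cutoff of $(h_k-u_k)/c$ completes the proof of (ii).

Thus every ball with $\overline{2B}\subset V$ is eventually free, and $\osc_BA_k\to0$ by \eqref{F1}. As $V$ is connected, a subsequence of $A_k$ converges in $V$ to a constant $A_V$. Test the equation for $h_k$ with a cutoff of $h_k-U$. Since $h_k\to U$ locally uniformly and weakly in $W^{1,p}$, and $a(A_k,\nabla U)\to a(A_V,\nabla U)$ in $L^{p'}_{\loc}$, monotonicity gives $\nabla h_k\to\nabla U$ in $L^p_{\loc}$. This proves (iii). The last assertion follows from (i) and the interior gradient estimate.
\end{proof}

We call $U$ a \emph{blow-up}. At each fixed $x\in F_1$ there is a nonzero blow-up, by \eqref{basic} and the positivity of the upper density. For such a $U$, take a ball in a component $V$ that touches $\partial V$ at a point $z$. Comparison with a rescaled Hopf barrier shows that
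\begin{equation}\label{hopf}
\text{a smooth function $\vphi$ with $\vphi(z)=0$ and $\nabla\vphi(z)\ne0$ satisfies $\vphi\le U\mathbf 1_V$ near $z$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{above}]
If the two measures are not singular, Section \ref{secred} provides a set to which the discussion above applies, with $\tau>1$. Then \eqref{hopf} contradicts Lemma \ref{blow}(i).
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{The strategy}
We prove Proposition \ref{prop}, so $s=n$ and $\tau=1$ from now on. We first choose a half-ball in which $u$ is almost linear and has almost the largest possible flux, normalized to be $1$. Maximality makes the blow-ups viscosity supersolutions of a one-phase problem. It follows that, while $u$ stays $\delta$-flat, the flux can exceed $1$ only by a small multiple of $\delta$.

We then pass to smaller scales, and stop when the flux drops or the level sets tilt. Flux is conserved and cannot rise, so it cannot drop everywhere. A square function estimate bounds the tilt by the variation of the flux. Hence the process never stops on a set of positive measure, and this set gives the Lipschitz graph. We follow the flux because the gradient of $u$ need not converge when $A$ has no boundary limit.

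\subsection{The maximal flux}
Let $A_0\in\MM$ and $\xi\neq0$. We say that $(y,\rho,A_0,\xi)$ is \emph{$\ve$-flat} if
\[
\avint_{B^+}\Bigl(\frac{|u(z)-\xi\cdot(z-y)|}\rho+|A(z)-A_0|\Bigr)dz<\ve,\qquad B^+=\{z\in B(y,\rho):\xi\cdot(z-y)>0\}.
\]
For $j,K\in\mathbb N$, let $\theta_{j,K}(x,r)$ be the supremum of $\Pi(A_0,\xi)$ over the $1/j$-flat quadruples with $\rho<r$ and $|y-x|<K\rho$. It is $0$ if there are none, and it is lower semicontinuous in $x$. Put
\[
\theta_{j,K}(x)=\lim_{r\to0}\theta_{j,K}(x,r),\qquad\theta_j(x)=\sup_K\theta_{j,K}(x),\qquad\theta(x)=\lim_{j\to\infty}\theta_j(x).
\]
These functions are bounded on $F_1$, because blow-ups are $L$-Lipschitz. Choose a compact set $F\subset F_1$ of positive measure on which $\theta$ is continuous and the limits in $r$ and in $j$ are uniform. Fix $x_0\in F$ with $\mu(B(x_0,r)\setminus F)=o(r^n)$.

\begin{lemma}\label{touch}
Let $U\ge0$ be Lipschitz in $\R^N$ and solve a frozen equation in $\{U>0\}$. Suppose that $\vphi\in C^1$ touches $U$ from below at $0$, with $U(0)=0$ and $\nabla\vphi(0)\ne0$. Then there are $\rho_i\to0$ and $\xi=c\nabla\vphi(0)$, with $c\ge1$, such that $U(\rho_iy)/\rho_i\to\xi\cdot y$ locally uniformly in $\{\xi\cdot y\ge0\}$.
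\end{lemma}

\begin{proof}
We may assume that $\nabla\vphi(0)=k_0e_N$, with $k_0>0$. A limit $U_0$ of dilations of $U$ satisfies $U_0\ge k_0y_N$, so it is a solution in $\Hh$. As $r\downarrow0$, the quantity $k(r)=\inf_{\Hh\cap B(0,r)}U_0/y_N$ increases to a finite limit $k\ge k_0$. Take a limit $U_1$ of dilations $U_0(r_i\,\cdot)/r_i$, with $r_i\to0$. Then $U_1\ge ky_N$. By a diagonal argument it is enough to prove equality in $\Hh$.

Near a contact point $\nabla U_1\ne0$, so the strong maximum principle applies. If equality fails somewhere, then $U_1>ky_N$ throughout $\Hh$. For $z=(z',1)$ with $|z'|\le1$, compare $U_0(r_iy)/r_i$ with $k(3r_i)y_N+c\vphi_0(y-z)$ in the annulus $1/2\le|y-z|\le1$. Here $c>0$ is small and independent of $i$. We obtain $U_0(r_iy)/r_i\ge(k(3r_i)+c')y_N$ for $|y'|\le1$ and $0<y_N\le1/2$. So $k\ge k(3r_i)+c'$ for all large $i$, which is impossible.
\end{proof}

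\begin{lemma}\label{visc}
Let $U$ be a blow-up along points $x_k\in F$ with $x_k\to x_0$, and let $V$ be a component of $\{U>0\}$. If $\vphi\in C^1$ touches $U\mathbf 1_V$ from below at $z\notin V$, and $\nabla\vphi(z)\ne0$, then $\Pi(A_V,\nabla\vphi(z))\le\theta(x_0)$. In particular, $\theta(x_0)>0$.
\end{lemma}

\begin{proof}
Let $\xi$ and $\rho_i$ be given by Lemma \ref{touch} for $U\mathbf 1_V$ at $z$. The set $\{\vphi>0\}$ lies in $V$ near $z$, and it fills all but a vanishing fraction of the half-ball of radius $\rho_i$ in the direction $\xi$. So, given $j$, we can fix $\rho=\rho_i$ such that $(x_k+r_kz,r_k\rho,A_V,\xi)$ is $1/j$-flat for all large $k$. For $K>|z|/\rho$ we get
\[
\Pi(A_V,\nabla\vphi(z))\le\Pi(A_V,\xi)\le\limsup_k\theta_{j,K}(x_k,2\rho r_k)\le\theta(x_0)+\sup_F(\theta_j-\theta).
\]
Let $j\to\infty$. The positivity of $\theta(x_0)$ follows from \eqref{hopf}.
\end{proof}

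Multiplying $u$ by a constant, we assume that $\theta(x_0)=1$. From now on, implicit constants may depend on $n,p,\Lambda,L_0$ and $L$. We call such constants \emph{structural}.

\subsection{Linearization}
A \emph{model} is a pair $(U,A)$ with the following properties. The matrix $A\in\MM$ is constant. The function $U\ge0$ is $L$-Lipschitz in $\R^N$ and solves the frozen equation in $\{U>0\}$. Finally,
\begin{equation}\label{V}
\Pi(A,\nabla\vphi(z))\le1\quad\text{if $\vphi\in C^1$ touches $U$ from below at a zero $z$ of $U$ and $\nabla\vphi(z)\neq0$.}
\end{equation}
The pairs $(U\mathbf 1_V,A_V)$ of Lemma \ref{visc} are models. Write $P(y)=\lambda(A)y_N$ and fix a structural $c\in(0,1/2)$. A model is \emph{$\delta$-flat} if
\[
\avint_{B(te_N,ct)}|U-P|\le\delta t\qquad\text{for all }t\ge1.
\]
This property is preserved by $U\mapsto U(R\,\cdot)/R$ for $R\ge1$. Put
\[
b=D_\xi a(A,\lambda(A)e_N),\qquad\LL_0=\dv(b\nabla\,\cdot\,),\qquad\zeta=\nabla_\xi\Pi(A,\lambda(A)e_N).
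\]
By homogeneity, $\zeta_N=(p-1)/\lambda(A)>0$.

\begin{lemma}\label{linear}
Let $(U_j,A_j)$ be $\delta_j$-flat models, with $\delta_j\to0$ and $A_j\to A$. Then $U_j\to P$ locally uniformly in $\overline\Hh$. Along a subsequence, $(U_j-P_j)/\delta_j$ converges in $C^\infty_{\loc}(\Hh)$ to a function $h$ with $\LL_0h=0$ and
\begin{equation}\label{hbound}
|\nabla h(y)|\le C\Bigl(\frac{1+|y|}{y_N}\Bigr)^C,\qquad\zeta\cdot\nabla h\le0\quad\text{in }\Hh.
\end{equation}
The constant $C$ is structural.
\end{lemma}

\begin{proof}
\emph{Step 1.} Any limit $U$ of the $U_j$ equals $P$ on $B(e_N,c)$. The set of points of $\Hh$ near which $U=P$ is relatively closed. Indeed, at a limit point we have $U>0$ and $\nabla U\ne0$, so $U$ is analytic there. Hence $U_j\to P$ locally uniformly in $\overline\Hh$, and smoothly in $\Hh$. Applying this to dilations of $U_j$, we get
\[
\ve_j:=\sup_{y\in\R^N}\frac{(P_j-U_j)_+(y)}{1+|y|}\to0.
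\]

\emph{Step 2.} Suppose that $\delta_j\le\delta_j'\to0$ and that $h_j=(U_j-P_j)/\delta_j'$ satisfies $h_j\ge-C(1+|y|)$ in $\R^N$. In compact subsets of $\Hh$, the function $h_j$ solves a linear equation whose coefficients tend smoothly to $b$. By Harnack's inequality, a subsequence converges in $C^\infty_{\loc}(\Hh)$ to some $h$ with $\LL_0h=0$. Let $h_*(y)=\liminf_{j\to\infty,\,z\to y}h_j(z)$. This function is lower semicontinuous. It equals $h$ in $\Hh$, and it equals $+\infty$ in $\{y_N<0\}$ because $U_j\ge0$.

We claim the following comparison principle in the strip $\Sigma=\{0\le y_N\le T\}$.
\begin{itemize}
\item[(C)] Let $\vphi$ be smooth in $\Sigma$ with polynomial growth. Suppose that $\LL_0\vphi=0$ in $\Sigma$, that $\zeta\cdot\nabla\vphi=0$ for $y_N=0$, and that $\vphi\le h$ for $y_N=T$. Then $\vphi\le h_*$ in $\Sigma$.
\end{itemize}
For small $\ve$, the positive function $\psi=(2-\exp(y_N-T))\exp(\ve\sqrt{1+|y'|^2})$ satisfies $\LL_0\psi<0$ and $\zeta\cdot\nabla\psi<0$ in $\Sigma$. If (C) fails, then for small $\ve'>0$ the function $h_*-\vphi+\ve'\psi$ has a negative minimum over $\Sigma$, at some point $z$. Necessarily $z_N=0$.

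Extend $\widetilde\vphi=\vphi-\ve'\psi-|y-z|^4$ smoothly across $\partial\Hh$. Then $h_*-\widetilde\vphi$ has a strict local minimum at $z$, while $\LL_0\widetilde\vphi(z)>0$ and $\zeta\cdot\nabla\widetilde\vphi(z)>0$. Along a subsequence, $P_j+\delta_j'\widetilde\vphi$ plus a constant touches $U_j$ from below at points $z_j\to z$. If $U_j(z_j)>0$, the first inequality contradicts the equation for $U_j$. If $U_j(z_j)=0$, the second contradicts \eqref{V}. This proves (C).

\emph{Step 3.} We show that $\ve_j\le C\delta_j$ for large $j$, with $C$ structural. If no constant works, there is a sequence of models with $\delta_j\to0$ and $\ve_j/\delta_j\to\infty$. Choose $y_j$ with $(P_j-U_j)(y_j)\ge\frac12\ve_jR_j$, where $R_j=1+|y_j|$. Dilate by $R_j$ and apply Step 2 with $\delta_j'=\ve_j$. The limit $h$ vanishes on $B(e_N,c)$, and hence in $\Hh$. By (C) with $\vphi=0$, we have $h_*\ge0$. This contradicts $h_j(y_j/R_j)\le-1/2$.

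So Step 2 applies with $\delta_j'=\delta_j$. We have $h\ge-C(1+|y|)$ and $\avint_{B(te_N,ct)}|h|\le t$ for $t\ge1$. A Harnack chain and interior estimates now give the first bound in \eqref{hbound}.

\emph{Step 4.} It remains to find the sign of $\zeta\cdot\nabla h$. After a linear change of variables that preserves each horizontal plane, we may assume that $\LL_0=\Delta$ and $\zeta=(\zeta',1)$. For $k\in\R^n$ put
\[
\mathsf m_t(k)=\cosh(t|k|)-i\,\zeta'\cdot k\,\frac{\sinh(t|k|)}{|k|}.
\]
This is smooth in $k$, and $|\mathsf m_t(k)|\ge\cosh(t|k|)$. Define $\vphi_T(\cdot,t)$, for $0\le t\le T$, by applying the Fourier multiplier $\mathsf m_t/\mathsf m_T$ to $h(\cdot,T)$. Then $\vphi_T$ satisfies the hypotheses of (C), so $\vphi_T\le h$.

Let $h^\phi$ and $\vphi_T^\phi$ denote the horizontal convolutions with a probability density $\phi\in C_c^\infty(\R^n)$. For $y_N\le1$, all horizontal derivatives of $h^\phi$ are $O((1+|y'|)^Cy_N^{-C})$, with one exponent $C$. By integrating $\partial_N^2h^\phi=-\Delta'h^\phi$ repeatedly, we see that $h^\phi$ is smooth up to $\partial\Hh$, with derivatives of polynomial growth. Now $1/\mathsf m_T(k)=1/\mathsf m_1(Tk)$, and $1/\mathsf m_1$ is a Schwartz function equal to $1+i\zeta'\cdot k+O(|k|^2)$. Therefore, as $T\to0$,
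\[
h^\phi(y',0)\ge\vphi_T^\phi(y',0)=h^\phi(y',0)+T\,\zeta\cdot\nabla h^\phi(y',0)+O(T^2).
\]
Thus $\zeta\cdot\nabla h^\phi\le0$ on $\partial\Hh$.

The function $w=(\zeta\cdot\nabla h^\phi)_+$, extended by zero, is therefore subharmonic in $\R^N$. For each $\ve>0$ it satisfies $\sup_{B(0,R)}w\le C_\ve(\avint_{B(0,2R)}w^\ve)^{1/\ve}$. For small $\ve$, the right side is bounded for $R\ge1$, by the first bound in \eqref{hbound}. A bounded subharmonic function in $\Hh$ with zero boundary values is nonpositive, so $w=0$. Finally, let $\phi$ tend to a point mass.
\end{proof}

\subsection{The good points}
We first record a consequence of \eqref{basic} and \eqref{harn}. Suppose that functions $u_k$ as in \eqref{setting} converge in $L^1_{\loc}(\R^N)$ to an $L$-Lipschitz function $U$. There is a structural $c_1>0$ such that, for every $A_0\in\MM$,
\begin{equation}\label{mass}
|U-\lambda(A_0)y_N|\le c_1r\ \text{ in }\Hh\cap B(0,r)\quad\Longrightarrow\quad\liminf_k\mu_k(B(0,r))\ge2c_1r^n.
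\end{equation}
To see this, take $r=1$, $B'=B(e_N/4,1/8)$, and let $B''\subset\Hh$ be a small ball of fixed size close to the origin.

By the definition of $\theta(x_0)=1$, there are $1/k$-flat quadruples $(y_k,\rho_k,A_0^k,\xi_k)$ whose fluxes tend to $1$, with $|y_k-x_0|<K_k\rho_k$. For each $k$, the radius $\rho_k$ can be taken as small as we wish. So we may assume that $K_k\rho_k\to0$ and $\mu(B(y_k,\rho_k)\setminus F)\le\rho_k^n/k$. By Lemma \ref{blow}, we may also assume that $u(y_k+\rho_k\,\cdot)/\rho_k$ is within $1/k$ of an $L$-Lipschitz function in $L^1(B(0,1))$. Passing to a subsequence and rotating, we have $A_0^k\to A_*$ and $\xi_k\to\lambda(A_*)e_N$.

Choose $r_k$ with $\rho_k/r_k\to\infty$ slowly enough, and put $u_k=u(y_k+r_k\,\cdot)/r_k$. Along a subsequence, $u_k$ converges in $L^1_{\loc}(\R^N)$ to an $L$-Lipschitz function equal to $\lambda(A_*)y_N$ in $\Hh$. Also $A_k\to A_*$ in $L^2_{\loc}(\Hh)$ and, with $F_k=(F-y_k)/r_k$,
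\begin{equation}\label{dust}
\mu_k(B(0,r)\setminus F_k)\to0\qquad\text{for every }r.
\end{equation}
By \eqref{mass}, every point of $\partial\Hh$ is a limit of points of $F_k$. So Lemma \ref{blow} applies to this sequence, with $V=\Hh$.

\emph{From now on we work with $u_k,A_k,\mu_k,F_k$ and drop the index $k$.} We use the following parameters, chosen in this order:
\begin{itemize}
\item large integers $R$ and $j_0$, and a small $\eta>0$, all fixed in Section \ref{secend};
\item $\kappa>0$, small in terms of $\eta$ and $j_0$;
\item $\delta>0$, small in terms of $\kappa$;
\item $k$, large in terms of everything else.
\end{itemize}
Constants are structural unless written $C_\kappa$. The symbol $o(1)$ refers to $k\to\infty$, with the other parameters fixed.

Let $d=\dist(\cdot,F)$. Let $\varrho\sim d$ be a regularized distance, with $|\nabla^j\varrho|\lesssim_jd^{1-j}$. Fix an even probability density $\phi\in C_c^\infty(B(0,1))$ and put $\Psi_z(y)=y+\kappa\varrho(y)z$. Off $F$ we use de Rham's regularization:
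\begin{gather*}
v=\int u\circ\Psi_z\;\phi(z)\,dz,\qquad\bar A=\int A\circ\Psi_z\;\phi(z)\,dz,\\
J=\int\operatorname{adj}(D\Psi_z)\,\bigl(a(A,\nabla u)\circ\Psi_z\bigr)\,\phi(z)\,dz.
\end{gather*}
These are smooth, and $v\lesssim d$ by \eqref{F0}. We set $v=0$ on $F$. Since $\operatorname{adj}(D\Psi_z)$ is affine in $z$, the regularization reproduces affine functions and constant fields. It changes a smooth function or field by $O(\kappa)$ in the scale invariant $C^2$ norm, with a constant controlled by the $C^3$ norm. By the Piola identity,
\begin{equation}\label{divJ}
0\le\dv J(y)\le C_\kappa\,d(y)^{-N}\mu\bigl(B(y,\kappa\varrho(y))\bigr).
\end{equation}
Where $\partial_Nv>0$, define the \emph{tilt} and the \emph{excess flux} by
\[
q=-\nabla'v/\partial_Nv,\qquad\sigma=J\cdot(-q,1)-1.
\]

Put $\lambda_\pm=\max_\MM\lambda^{\pm1}$, $C_1=2+2\lambda_-$ and $K=2\max(C_1,1/c_1)$. Put $c_0=10^{-3}(1+L+\lambda_+)^{-1}$ and $B_y=B(y,c_0v(y))$. A point $y$ is \emph{good} if $v(y)>0$, $\partial_Nv(y)\ge\frac12\lambda(\bar A(y))$, and
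\begin{itemize}
\item[(G1)] $\avint_{B_y}|\nabla u-\lambda(\bar A(y))e_N|\le\delta$,
\item[(G2)] $\mu(F\cap B(y,Kv(y)))\ge K^{-1}v(y)^n$,
\item[(G3)] $\sigma(y)\ge-\eta\delta$.
\end{itemize}
Locally uniformly in $\Hh$, we have $v\to\lambda(A_*)y_N$, $q\to0$ and $\sigma\to0$. By Lemma \ref{blow}, \eqref{mass} and \eqref{dust}, there are $H_k\to\infty$ such that all points with $|y'|\le H_k$ and $1/H_k\le y_N\le H_k$ are good.

Let $Q_0=[0,R)^n$. A point $y$ with $y_N\le H_k$ is \emph{accessible} if $y'\in\overline{Q_0}$, $v(y)\le1$, and the vertical segment from $y$ to height $H_k$ consists of good points. Accessible points lie in a fixed bounded set, because $\partial_Nv\gtrsim1$ on that segment. We shall use the convex function $G(r)=(1+r)^{p-2}r^2$, and we write $\sigma_-=\max(-\sigma,0)$.

\begin{lemma}\label{local}
Let $y$ be accessible and $t=v(y)$. There is an affine function $P$ of $z_N$, with slope $\sim1$, such that the box
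\[
\NN_y=\{z:\ |z'-y'|_\infty\le10t,\ \ t/10\le P(z)\le10t\}
\]
contains $y$, and $|v-P|\le t/100$ on it. Moreover, the following hold for all $z,\tilde z\in\NN_y$, with $\lambda=\lambda(\bar A)$.
\begin{itemize}
\item[(a)] $d\sim t$, \ $\sup_{B_z}u\lesssim t$, \ and \ $|\nabla v-\lambda e_N|+|J-a(\bar A,\lambda e_N)|\lesssim\delta$.
\item[(b)] $|\sigma|+t|\nabla\sigma|+t|\nabla^2v|\lesssim\eta\delta$ \ and \ $|\nabla v-\lambda e_N|\lesssim|q|+\eta\delta$. Also, $\avint_{B_z}G(|\nabla u-\nabla v(z)|)\lesssim(\eta\delta)^2$.
\item[(c)] $\sigma\le C\kappa\delta$, \ $t|\nabla\sigma|\lesssim|\sigma|+\kappa\delta$, \ and \ $\sigma_-(z)\le C_2(\sigma_-(\tilde z)+\kappa\delta)$, with $C_2\ge2$ structural.
\item[(d)] $B_z$ is free, and $\osc_{B_z}A+t^{-n}\mu(B_z)=o(1)$, uniformly in $y$ and $z$.
\item[(e)] $\mu(B(z,C_1v(z)))\ge c_1v(z)^n$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by compactness, letting first $k\to\infty$ and then $\delta\to0$. It suffices to check the assertions in the limit, along subsequences and for arbitrary choices of $y$.

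Fix $\delta$ and rescale about $y$ so that $t=1$. By (G2), the point $y$ is within distance $K$ of $F$. So Lemma \ref{blow} gives a blow-up $U$, up to a bounded translation, and Lemma \ref{visc} applies to it. We may assume that $\varrho$ converges smoothly away from the limit of $F$. Then $v$ converges to the corresponding regularization of $U$, which we still call $v$.

The good segment becomes an infinite ray. On it, $v(z)\sim1+|z-y|$ and $|v-U|\lesssim\kappa d\lesssim\kappa v$. By the choice of $c_0$, the balls $B_z$ centered on the ray lie compactly in one component $V$ of $\{U>0\}$. By Lemma \ref{blow}(iii), condition (G1) becomes
\[
\avint_{B_z}|\nabla U-\lambda(A_V)e_N|\le\delta.
\]
Apply Poincar\'e's inequality along a chain of these balls. We obtain $P(z)=\lambda(A_V)(z_N-c)$ with $\avint_{B_z}|U-P|\lesssim\delta v(z)$ for all $z$ on the ray. As $U$ is Lipschitz, $P(y)\in[1/2,2]$. After a translation and a dilation by a bounded factor, $y=e_N$ and $(U\mathbf 1_V,A_V)$ is a $C\delta$-flat model.

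Now let $\delta\to0$. By Lemma \ref{linear}, $(U-P)/\delta\to h$ in $C^\infty_{\loc}(\Hh)$, where $h$ satisfies \eqref{hbound}. In particular, a fixed neighborhood of $\NN_y$ that contains all the balls $2B_z$ lies compactly in $V$ when $\delta$ is small. So (d) follows from Lemma \ref{blow}, and (e) follows from \eqref{mass}. We also get $d\sim z_N$ near $\NN_y$ and near the ray. There, in scale invariant norms,
\[
\frac{v-P}\delta\to h+O(\kappa)\ \text{ in }C^2,\qquad\frac{J-a(A_V,\nabla P)}\delta\to b\nabla h+O(\kappa)\ \text{ in }C^1.
\]
This gives (a) and the bound for $v-P$.

The function $\xi\mapsto a(A_V,\xi)\cdot\xi/\xi_N=\Pi(A_V,\xi)|\xi|/\xi_N$ has gradient $\zeta$ at $\nabla P$. Hence
\[
\sigma/\delta\to-D+O(\kappa)\ \text{ in }C^1,\qquad\text{where }D=-\zeta\cdot\nabla h.
\]
By Lemma \ref{linear}, $D$ is a nonnegative solution of $\LL_0D=0$. So (c) follows from Harnack's inequality and the gradient estimate.

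By (G3), $D\le\eta+C\kappa\lesssim\eta$ on the whole ray. Therefore $D+z_N|\nabla D|+z_N^2|\nabla^2D|\lesssim\eta$ in each region $\{z_N\ge c(1+|z'|)\}$, with a constant depending on $c$. By \eqref{hbound}, $\nabla^2h(z+r\zeta)\to0$ as $r\to\infty$. So, near $\NN_y$,
\[
|\nabla^2h(z)|=\Bigl|\int_0^\infty\nabla^2D(z+r\zeta)\,dr\Bigr|\lesssim\eta.
\]
Also $|\nabla h|\lesssim|\nabla'h|+D$, since $\zeta_N\sim1$. Together with the strong convergence of $\nabla u$ in Lemma \ref{blow}(iii), these estimates give (b).
\end{proof}

\subsection{The bad cubes}
We use the values of $v$ as a vertical coordinate. Put
\[
f(x,t)=\sup\{y_N\le H_k:\ v(x,y_N)\le t\},\qquad Y(x,t)=(x,f(x,t)).
\]
Let $y$ be accessible. By Lemma \ref{local}, applied to $y$ and to the accessible points above it, $v$ increases along the vertical segment above each point of $\NN_y$. Hence $Y$ is a smooth bi-Lipschitz map of
\begin{equation}\label{nbhd}
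\{(x,t):\ |x-y'|_\infty\le8v(y),\ \ v(y)/8\le t\le8v(y)\}
\end{equation}
into $\NN_y$. On this set we regard $q,\sigma,J,\bar A$ as functions of $(x,t)$. We have
\[
v\circ Y=t,\qquad\nabla_xf=q,\qquad\nabla v\circ Y=(-q,1)/f_t,\qquad|\nabla^2f|\sim|\nabla^2v|\circ Y.
\]

Consider the dyadic cubes $Q\subset Q_0$ of side $\ell(Q)\le1$. Put $W_Q=\overline Q\times[\ell(Q)/2,\ell(Q)]$, and let $W_Q^*$ be its $\ell(Q)/100$-neighborhood. Let $\bad$ be the family of maximal cubes $I$ such that some point of $Y(W_I)$ is not good. Let $\tree$ be the family of cubes not contained in any bad cube. The unit cubes belong to $\tree$.

By induction on the generation, all points of $Y(W_Q)$ are accessible when $Q\in\tree$. For each such point, the set \eqref{nbhd} contains $W_Q^*$ and the boxes of the children of $Q$. So Lemma \ref{local} also holds on $Y(W_I)$ for $I\in\bad$. Note too that $B_y\subset Y(W^*_Q)$ for $y\in Y(W_Q)$.

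By Lemma \ref{local}(a), each bad cube belongs to at least one of the families
\[
\bad_i=\{I\in\bad:\text{(G$i$) fails somewhere on }Y(W_I)\},\qquad i=1,2,3.
\]
If (G1) fails at $z$, then Lemma \ref{local}(b) gives $\delta\lesssim|q(z)|+\eta\delta$. Since $t|\nabla q|\lesssim\eta\delta$ and $\eta$ is small,
\begin{equation}\label{tilt}
|q|\gtrsim\delta\quad\text{on }W_I,\qquad I\in\bad_1.
\end{equation}

For $Q\in\tree$ with side $\ell$, define
\begin{gather*}
\alpha_Q=\sup_{y\in Y(W_Q)}\osc_{B_y}A,\qquad\mu_Q=\ell^{-n}\mu(Y(W_Q^*)),\\
\beta_Q^2=\ell^{-N}\int_{Y(W_Q^*)}\bigl(G(|\nabla u-\nabla v|)+\ell^2|\nabla^2v|^2\bigr).
\end{gather*}
By Lemma \ref{local}, $\beta_Q\lesssim\delta$ and $\alpha_Q+\mu_Q=o(1)$, uniformly in $Q$.

\begin{lemma}\label{errors}
We have $\sum_{Q\in\tree}(\alpha_Q^2+\mu_Q)|Q|+\sum_{I\in\bad_2}|I|=o(1)$.
\end{lemma}

\begin{proof}
The sets $Y(W_Q^*)$ have bounded overlap, miss $F$, and lie in a fixed ball $B_*$. So $\sum\mu_Q|Q|=o(1)$ by \eqref{dust}.

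Suppose that (G2) fails at $z\in Y(W_I)$. By Lemma \ref{local}(e) and the choice of $K$, we have $\mu(B(z,C_1v(z))\setminus F)\gtrsim|I|$. Apply Vitali's covering lemma to the horizontal projections of these balls. With \eqref{dust}, this gives $\sum_{\bad_2}|I|=o(1)$.

Finally, for $Q\in\tree$ pick $y_Q\in Y(W_Q)$ and put $E_Q=F\cap B(y_Q,K\ell(Q))$. By (G2), $\mu(E_Q)\gtrsim|Q|$. The balls $B_y$, $y\in Y(W_Q)$, are free. So there are structural constants $C$ and $K'$ with $\alpha_Q\le\alpha_{K'}(x,r)$ whenever $x\in E_Q$ and $C\ell(Q)\le r\le2C\ell(Q)$. In each generation the sets $E_Q$ have bounded overlap. Enlarging $B_*$, we obtain
\[
\sum_{Q\in\tree}\alpha_Q^2|Q|\lesssim\mu(B_*)\,\sup_{x\in F}\int_0^{2C}\alpha_{K'}(x,r)^2\,\frac{dr}r.
\]
The measure $\mu(B_*)$ is bounded in $k$, by \eqref{basic}. In the original coordinates the integral runs over $(0,2Cr_k)$, so it tends to zero by the choice of $F_1$.
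\end{proof}

Fix $m\ge1$; no constant and no $o(1)$ term below depends on $m$. Put
\[
\tree_m=\{Q\in\tree:\ell(Q)\ge2^{-m}\},\qquad\WW=\bigcup_{Q\in\tree_m}W_Q.
\]
Let $E_m$ be the union of the cubes of $\tree$ with side $2^{-m}$. The boundary of $\WW$ is contained in the union of:
\begin{itemize}
\item the top $\overline{Q_0}\times\{1\}$;
\item the lateral walls $\partial Q_0\times[0,1]$;
\item the floor $\overline{E_m}\times\{2^{-m-1}\}$;
\item the tops and walls of the boxes $I\times[0,\ell(I)]$, for $I\in\bad$ with $\ell(I)\ge2^{-m}$.
\end{itemize}
The bad cubes are disjoint, so
\begin{equation}\label{bdry}
\HH^n(\partial\WW)+\sum_{Q\in\tree_m:\ W_Q^*\not\subset\WW}|Q|\lesssim|Q_0|.
\end{equation}

\subsection{The equation in the new variables}
Write $t=x_N$ and denote derivatives by subscripts. Repeated indices are summed, with $i,l,r$ running from $1$ to $n$ and $j$ from $1$ to $N$. Put
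\[
\mathbf B=(f_tJ',\sigma),\qquad g=f_t\,(\dv J)\circ Y,\qquad S=\int_\WW t\,|\nabla^2f|^2.
\]
The chain rule gives the exact conservation law
\begin{equation}\label{cons}
\dv_{x,t}\mathbf B=g.
\end{equation}

\begin{lemma}\label{system}
There are a smooth uniformly elliptic matrix $M$ and a function $0\le\gamma\lesssim\kappa\delta$ on $\WW$ such that
\begin{equation}\label{DB}
\nabla\mathbf B=-M\nabla^2f+O(\gamma/t),\qquad|\nabla M|+|g|\lesssim\gamma/t,\qquad\int_\WW|g|=o(1).
\end{equation}
Moreover,
\begin{equation}\label{Gamma}
\Gamma:=\int_\WW\frac{\gamma^2}t\lesssim\kappa^2\bigl(S+\delta^2|Q_0|\bigr)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Set $\gamma_Q=\kappa\beta_Q+C_\kappa(\alpha_Q+\mu_Q)$, with $C_\kappa$ large. Let $\gamma=\gamma_Q$ on $W_Q$, taking the maximum on common faces. The bounds for $g$ follow from \eqref{divJ} and Lemma \ref{errors}.

Fix $Q\in\tree$ and $y\in Y(W_Q)$, and rescale so that $\ell(Q)=1$. Put $B=\frac12B_y$ and $A_0=A_{B_y}$. Let $l$ be the affine function with the same mean and the same mean gradient as $v$ on $B_y$. Its gradient $\xi$ satisfies $|\xi|\sim1$, and Poincar\'e's inequality gives
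\[
\avint_{B_y}G(|\nabla u-\xi|)\lesssim\beta_Q^2.
\]
The regularization reproduces $l$. So, on $B$, the difference $|u-v|$ is at most $C\kappa$ times an average of the functions $|\nabla u-\xi|\circ\Psi_z$. By Jensen's inequality, $\avint_BG(|u-v|/C\kappa)\lesssim\beta_Q^2$. Since $G$ is convex and $u-v$ is bounded, we deduce that $\avint_B|u-v|^2\lesssim\kappa\beta_Q^2$. Hence
\begin{equation}\label{ul}
\avint_B|u-l|^2\lesssim\kappa\beta_Q^2+\int_{B_y}|\nabla^2v|^2\lesssim\beta_Q^2.
\end{equation}

\emph{Proof of \eqref{DB}.} Put $b_0=D_\xi a(A_0,\xi)$ and write
\[
a(A,\nabla u)=a(A_0,\xi)+b_0(\nabla u-\xi)+\mathcal R.
\]
By Taylor's formula, $|\mathcal R|\lesssim G(|\nabla u-\xi|)+|A-A_0|$. So $\|\mathcal R\|_{L^1(B)}\lesssim\beta_Q^2+\alpha_Q$. Let $w$ be the convolution of $\mu|_B-\dv(\mathbf 1_B\mathcal R)$ with the fundamental solution of $\dv(b_0\nabla\,\cdot\,)$. Then
\[
\|w\|_{L^1(B)}\lesssim\beta_Q^2+\alpha_Q+\mu_Q.
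\]
The function $h=u-l-w$ solves $\dv(b_0\nabla h)=0$ in $B$. By \eqref{ul}, its derivatives near $y$ are $O(\beta_Q+\alpha_Q+\mu_Q)$.

Now regularize. Near $y$, the contributions of $w$, $\nabla w$ and $\mathcal R$ are at most $C_\kappa(\beta_Q^2+\alpha_Q+\mu_Q)$ in $C^2$. We have $C_\kappa\beta_Q\le\kappa$, since $\delta$ is small. Thus $\nabla^2v=\nabla^2h+O(\gamma_Q)$ and $\nabla J=b_0\nabla^2h+O(\gamma_Q)$. It follows that, at $y$,
\[
\nabla J=b_0\nabla^2v+O(\gamma_Q),\qquad|\nabla^2v|\lesssim\beta_Q+\gamma_Q,\qquad|\nabla\bar A|\lesssim\gamma_Q.
\]
In particular, $\delta|\nabla^2f|\lesssim\gamma_Q$.

Let $\lambda=\lambda(\bar A)$, $\bar a=a(\bar A,\lambda e_N)$ and $b=D_\xi a(\bar A,\lambda e_N)$. By Lemma \ref{local}, the quantities $b_0,J,q,f_t$ differ from $b,\bar a,0,1/\lambda$ by $O(\delta)$. Differentiate $\mathbf B=(f_tJ',\,J\cdot(-q,1)-1)$, using $\nabla v\circ Y=(-q,1)/f_t$. We obtain \eqref{DB} with
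\[
MX=\bigl((b\widetilde X)'-X_N\bar a',\ \ \lambda(b\widetilde X)_N+\bar a'\cdot X'\bigr),\qquad\widetilde X=(X',\lambda X_N).
\]
This matrix is a smooth function of $\bar A$. It is elliptic, because $MX\cdot X=b\widetilde X\cdot\widetilde X$.

\emph{Proof of \eqref{Gamma}.} Since $|\xi|\sim1$, for all $\xi'$ we have
\[
\bigl(a(A,\xi')-a(A,\xi)\bigr)\cdot(\xi'-\xi)\gtrsim G(|\xi'-\xi|)\gtrsim|a(A,\xi')-a(A,\xi)|\,|\xi'-\xi|.
\]
Test the equation $\dv(a(A,\nabla u)-a(A_0,\xi))=\mu$ with $\chi^{\max(p,2)}(u-l)$, where $\chi$ is a cutoff for $\frac12B$ in $B$. Both $u-l$ and $A-A_0$ are bounded, so Young's inequality gives
\[
\avint_{\frac12B}G(|\nabla u-\xi|)\lesssim\avint_B|u-l|^2+\alpha_Q^2+\mu_Q.
\]
Use \eqref{ul}, and cover $Y(W_Q)$ by boundedly many balls $\frac12B$. This yields
\[
\int_{Y(W_Q)}G(|\nabla u-\nabla v|)\lesssim\kappa\beta_Q^2+\int_{Y(W_Q^*)}|\nabla^2v|^2+\alpha_Q^2+\mu_Q.
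\]
Undo the scaling and sum over $\tree_m$. For the cubes with $W_Q^*\not\subset\WW$, use \eqref{bdry} and $\beta_Q\lesssim\delta$. By Lemma \ref{errors},
\[
\sum_{\tree_m}\beta_Q^2|Q|\lesssim\kappa\sum_{\tree_m}\beta_Q^2|Q|+S+\delta^2|Q_0|+o(1).
\]
The sum is finite, so the first term on the right can be absorbed. Then \eqref{Gamma} follows from Lemma \ref{errors}.
\end{proof}

\subsection{The key lemma about the flux and the tilt}

\begin{lemma}[Key lemma]\label{key}
We have
\begin{equation}\label{key1}
\sum_{I\in\bad_1,\ \ell(I)\ge2^{-m}}|I|\lesssim\eta|Q_0|.
\end{equation}
Moreover, there is a structural $C_3$ such that, for each fixed $\delta'\in[C_3\kappa\delta,\delta]$,
\begin{equation}\label{key2}
\HH^n\bigl(\{(x,t)\in\partial\WW:\ t<1,\ \sigma(x,t)>-\delta'\}\bigr)\gtrsim|Q_0|.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: an equation for $\sigma$.} From \eqref{cons} and \eqref{DB},
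\begin{equation}\label{two}
-M_{NN}f_{Nj}=\sigma_j+M_{Nl}f_{lj}+O(\gamma/t),\qquad M_{lj}f_{jl}=\sigma_t+O(\gamma/t).
\end{equation}
Define a vector field $Z$ by
\[
Z_i=\partial_t\mathbf B_i-c_{il}^jf_{jl},\qquad Z_N=\sigma_t-g,\qquad\text{where }\ c_{il}^j=\frac{M_{ij}M_{Nl}-M_{lj}M_{Ni}}{M_{NN}}.
\]
The coefficients $c_{il}^j$ are antisymmetric in $i$ and $l$. So \eqref{cons} gives
\[
\dv Z=-(\partial_ic_{il}^j)f_{jl}=O(\gamma|\nabla^2f|/t).
\]
Insert \eqref{two} into $\partial_t\mathbf B_i=-M_{ij}f_{jN}+O(\gamma/t)$. We find
\[
Z_i=\frac{M_{ij}\sigma_j+M_{Ni}\sigma_t}{M_{NN}}+O(\gamma/t).
\]
Consequently,
\[
|Z|\lesssim|\nabla\sigma|+\gamma/t,\qquad Z\cdot\nabla\sigma=\frac{M\nabla\sigma\cdot\nabla\sigma}{M_{NN}}+O(\gamma|\nabla\sigma|/t).
\]
Let $\Phi\in C^{1,1}(\R)$ satisfy $0\le\Phi''\le2$. Then
\[
\dv\bigl(t\Phi'(\sigma)Z-\Phi(\sigma)e_N\bigr)=t\Phi''(\sigma)Z\cdot\nabla\sigma+t\Phi'(\sigma)\dv Z-\Phi'(\sigma)g.
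\]
Integrate over $\WW$, and let $\mathbf n$ be the outer normal. We obtain
\begin{multline}\label{green}
\int_{\partial\WW}\bigl(t\Phi'(\sigma)Z-\Phi(\sigma)e_N\bigr)\cdot\mathbf n\\
\ge c\int_\WW t\Phi''(\sigma)|\nabla\sigma|^2-C\Gamma-C\sup_\WW|\Phi'(\sigma)|\,\bigl((S\Gamma)^{1/2}+o(1)\bigr).
\end{multline}
Take $\Phi(\sigma)=\sigma^2$. By Lemma \ref{local}(b), $|\sigma|+t|Z|\lesssim\eta\delta$. So \eqref{bdry} gives
\begin{equation}\label{Ssigma}
\int_\WW t|\nabla\sigma|^2\lesssim\eta^2\delta^2|Q_0|+\Gamma+\delta(S\Gamma)^{1/2}+o(1).
\end{equation}

\emph{Step 2: the flux controls all second derivatives.} The Schur complement $\widetilde M_{il}=M_{il}-M_{iN}M_{Nl}/M_{NN}$ is uniformly elliptic. By \eqref{two},
\[
|\widetilde M_{il}f_{il}|\lesssim|\nabla\sigma|+\gamma/t,\qquad|\nabla^2f|\lesssim|\nabla_x^2f|+|\nabla\sigma|+\gamma/t.
\]
Since $q_l=f_l$, we also have
\[
|\nabla_x^2f|^2\lesssim\widetilde M_{il}f_{ir}f_{lr}=\widetilde M_{il}f_{il}f_{rr}+\widetilde M_{il}\bigl(\partial_r(q_lf_{ir})-\partial_i(q_lf_{rr})\bigr).
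\]
Multiply by $t$, and integrate the last term by parts in $x$. Here $|q|\lesssim\delta$ and $t|\nabla^2f|\lesssim\eta\delta$. So the boundary terms are $O(\eta\delta^2|Q_0|)$, and the terms containing $\nabla\widetilde M$ are $O(\delta(S\Gamma)^{1/2})$. By Young's inequality,
\[
S\lesssim\int_\WW t|\nabla\sigma|^2+\Gamma+\eta\delta^2|Q_0|.
\]
Combine this with \eqref{Ssigma} and \eqref{Gamma}. Since $S<\infty$, and $\kappa$ and $\delta$ are small, we conclude that
\begin{equation}\label{SG}
S\lesssim\eta\delta^2|Q_0|,\qquad\Gamma\lesssim\kappa^2\delta^2|Q_0|.
\end{equation}

\emph{Step 3: proof of \eqref{key1}.} Since $q=\nabla_xf$,
\[
\partial_t\bigl(t\,q\cdot q_t-\tfrac12|q|^2\bigr)-\dv_x(tf_{tt}\,q)=t\bigl(|q_t|^2-f_{tt}\dv_xq\bigr).
\]
Integrate over $\WW$. The only part of $\partial\WW$ with $\mathbf n=e_N$ is the top, where $q=o(1)$. Therefore
\[
\int_{\partial\WW\cap\{\mathbf n=-e_N\}}|q|^2\lesssim S+\eta\delta^2|Q_0|+o(1)\lesssim\eta\delta^2|Q_0|.
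\]
The domain of integration contains $I\times\{\ell(I)\}$ for each bad cube with $\ell(I)\ge2^{-m}$. So \eqref{key1} follows from \eqref{tilt}.

\emph{Step 4: proof of \eqref{key2}.} Apply \eqref{green} with $\Phi(\sigma)=(\sigma+\delta')_+^2$. By Lemma \ref{local}(c), wherever $\sigma>-\delta'$ we have $|\sigma|+t|Z|\lesssim\delta'$. So the boundary integrand is $O(\delta'^2)$ there, and it vanishes elsewhere. On the top we have $\sigma=o(1)$ and $t|Z|\lesssim\kappa\delta$, so the integrand equals $-\delta'^2+O(\delta'\kappa\delta)$. Let $\mathcal A$ denote the left side of \eqref{key2}. By \eqref{green} and \eqref{SG},
\[
\delta'^2|Q_0|\lesssim\delta'^2\mathcal A+(\delta'\kappa\delta+\kappa^2\delta^2)|Q_0|+o(1).
\]
For $C_3$ large, this gives \eqref{key2}.
\end{proof}

\subsection{The end of the proof of Theorem \ref{main}}\label{secend}
Put $\delta'=\frac12C_2^{-j_0-1}\eta\delta$. Choose $\kappa$ so small that $\max(C_3,4)\,\kappa\delta\le\delta'$.

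Let $I\in\bad_3$, so that $\sigma_->\eta\delta$ at some point of $W_I$. Consider a point $(x,t)\in\partial\WW$ on the top or on a wall of $I\times[0,\ell(I)]$, with $t\ge2^{-j_0}\ell(I)$. The segment from $(x,t)$ to $(x,\ell(I))$ lies in $\WW$, and the set \eqref{nbhd} attached to its upper end contains $W_I$. Apply the last inequality of Lemma \ref{local}(c) at most $j_0+1$ times along this segment. We get
\[
\sigma_-(x,t)\ge C_2^{-j_0-1}\eta\delta-2\kappa\delta\ge\delta'.
\]
Hence $I$ contributes at most $C2^{-j_0}|I|$ to the left side of \eqref{key2}. Now use the description of $\partial\WW$, together with \eqref{key1} and Lemma \ref{errors}. We obtain
\[
|Q_0|\lesssim R^{n-1}+|E_m|+\eta|Q_0|+2^{-j_0}|Q_0|+o(1).
\]
The implicit constant is structural, and $|Q_0|=R^n$. So we may fix $R$ and $j_0$ large and $\eta$ small, then $\kappa$ and $\delta$, and finally $k$, in such a way that $|E_m|\gtrsim|Q_0|$ for all $m$. The sets $E_m$ decrease, so $E_\infty=\bigcap_mE_m$ has positive measure.

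For $x\in E_\infty$, the point $Y(x,t)$ is accessible for all $0<t\le1$. Since $f_t\sim1$, the limit $f(x,0)=\lim_{t\to0}f(x,t)$ exists. Since $d(Y(x,t))\lesssim t$, the point $(x,f(x,0))$ belongs to $F$. If $x,\tilde x\in E_\infty$ and $t=|x-\tilde x|\le1$, then \eqref{nbhd} gives
\[
|f(x,0)-f(\tilde x,0)|\le|f(x,t)-f(\tilde x,t)|+Ct\lesssim|x-\tilde x|.
\]
So $f(\cdot,0)$ is Lipschitz on $E_\infty$, and it extends to a Lipschitz function on $\R^n$. Its graph meets $F$ in a set of positive $\HH^n$ measure. This proves Proposition \ref{prop}, and with it Theorem \ref{main}. \qed

\section{The proof of Theorem \ref{sharp}}

We obtain the operator from a quasiconformal change of variables, as in Caffarelli, Fabes and Kenig \cite{CFK}. The boundary is the graph of a classical lacunary series. It suffices to treat $n=1$, since one can then take the product with $\R^{n-1}$.

Let $c>0$ be small and put $\ve_j=c\,\varpi(c2^{-j})$. Then $\sum\ve_j^2=\infty$. Take $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $z=x+iy$ define
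\[
\Psi(z)=z+i\sum_{j\ge0}\ve_j2^{-j}\chi(2^jy)\sin(2^jz),\qquad b_j(x)=\sum_{0\le l<j}\ve_l\cos(2^lx).
\]
For $2^{-j}<|y|\le2^{1-j}$ we have
\[
|\bar\partial\Psi|\lesssim\ve_j,\qquad\partial\Psi=1+ib_j(x)+O(c).
\]
So $|\partial\Psi|\ge1/2$, and the dilatation of $\Psi$ is $O(\ve_j)$ there. Since $\|b_j\|^2_{L^2(0,2\pi)}\lesssim j$, the continuous map $\Psi$ lies in $W^{1,2}_{\loc}$. Thus it is quasiregular. As $\Psi(z)-z$ is bounded, Stoilow's factorization shows that $\Psi$ is a quasiconformal homeomorphism of the plane. In particular it is quasisymmetric \cite{AIM}:
\begin{equation}\label{qs}
|z_1-z_0|\ge|z_2-z_0|\quad\Longrightarrow\quad|\Psi(z_1)-\Psi(z_0)|\gtrsim|\Psi(z_2)-\Psi(z_0)|.
\end{equation}
On the real line, $\Psi(x)=x+if(x)$ with $f(x)=\sum\ve_j2^{-j}\sin(2^jx)$.

Let $\Omega=\Psi(\Hh)$. In $\Omega$ put
\[
u=\operatorname{Im}\Psi^{-1},\qquad A=\frac{D\Psi\,D\Psi^T}{\det D\Psi}\circ\Psi^{-1},
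\]
and put $u=0$ and $A=I$ elsewhere. By a change of variables, \eqref{setting} holds, and $\mu$ is the image under $\Psi$ of Lebesgue measure on $\R$. By \eqref{qs}, for $y>0$ and every real $x'$,
\[
|\Psi(z)-\Psi(x')|\gtrsim|\Psi(x'+y)-\Psi(x')|\ge y.
\]
So $\dist(\Psi(z),\pom)\gtrsim y$. For small $c$, this gives $|A-I|\le\varpi(\dist(\cdot,\pom))$.

Clearly $\mu(B(w,r))\le2r$ for all $w$ and $r$. Moreover,
\begin{equation}\label{zyg}
|f(x+h)-f(x)-hb_j(x)|\lesssim2^{-j}\qquad\text{for }|h|\le2^{-j}.
\end{equation}
By the law of the iterated logarithm for lacunary series \cite{We}, for almost every $x$ we have $\limsup b_j(x)=+\infty$ and $\liminf b_j(x)=-\infty$. The increments of $b_j(x)$ are at most $1$, so $|b_j(x)|\le1$ for infinitely many $j$. For those $j$, \eqref{zyg} gives $\mu(B(\Psi(x),C2^{-j}))\ge2^{-j}$. Hence $\Theta^{1,*}\sim1$ $\mu$-almost everywhere. So there is a bounded Borel set $E$ with $0<\HH^1(E)<\infty$ on which $\mu$ and $\HH^1$ are mutually absolutely continuous.

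On the other hand, when $|b_j(x)|$ is large, \eqref{zyg} and \eqref{qs} give $\mu(B(\Psi(x),c'|b_j(x)|2^{-j}))\le2^{1-j}$. So the lower density of $\mu$ vanishes $\mu$-almost everywhere. If $\mu$ charged a rotated Lipschitz graph, then, since $\mu\ll\HH^1$, it would have positive lower density at $\mu$-almost every point of that graph. Therefore (a) and (b) both fail. \qed

\section{Some corollaries}\label{seccor}

The first corollary needs no hypothesis on the domain.

\begin{corollary}
Let $1<p<\infty$ and suppose that
\[
\int_0^1\sup_x\bigl(\osc_{B(x,r)}A\bigr)^2\,\frac{dr}r<\infty.
\]
Then, in every open set $\Omega$, the conclusions of Theorems \ref{main} and \ref{above} hold for all Borel sets $E$ of finite $\HH^n$ or $\HH^s$ measure, respectively.
\end{corollary}

\begin{proof}
We have $\alpha_K(x,r)\lesssim_K\osc_{B(x,r)}A$, so \eqref{SD} holds at every point.
\end{proof}

This covers the $p$-Laplacian and all matrices with a square Dini modulus of continuity. It also covers all matrices of Dini mean oscillation, because $(\osc_BA)^2\lesssim\avint_B|A-A_B|$. In particular it contains the classes considered in \cite{PPT,MMPT,MMP}.

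The second corollary applies to DKP operators, with any Carleson constant. It requires neither corkscrews nor connectivity.

\begin{corollary}
Let $1<p<\infty$ and let $\pom$ be $n$-Ahlfors regular. Suppose that $A\in W^{1,2}_{\loc}(\Omega)$ and
\[
\int_{B\cap\Omega}|\nabla A(y)|^2\dist(y,\pom)\,dy<\infty\qquad\text{for every ball }B.
\]
Then \textup{(a)} and \textup{(b)} of Theorem \ref{main} hold for every Borel set $E\subset O\cap\pom$ with $\HH^n(E)<\infty$. In particular, if $\HH^n\ll\mu$ on $O\cap\pom$, then $O\cap\pom$ is $n$-rectifiable.
\end{corollary}

\begin{proof}
Since $n>N-p$, an Ahlfors regular set has uniformly positive $p$-capacity density. So, for small $\ve_0$, every small free ball satisfies $\frac32B\subset\Omega$. By Poincar\'e's inequality, for small $r$,
\[
\alpha_K(x,r)^2\lesssim_Kr^{2-N}\int_{\{y\in B(x,r)\cap\Omega:\ \dist(y,\pom)\ge r/2K\}}|\nabla A|^2\,dy.
\]
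Integrate with respect to $dr/r$, and with respect to $\HH^n$ over a bounded part of $\pom$. By Fubini's theorem and upper regularity, the result is bounded by an integral of the kind in the hypothesis. Hence \eqref{SD} holds $\HH^n$-almost everywhere on $\pom$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
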